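\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{tikz}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Ub}{\overline{U}}
\allowdisplaybreaks[4]

\begin{document}
\title[Stopping a Gas with One Piston]{Stopping a Gas with One Piston: Exact Controllability for Large Data and the Minimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an isentropic gas, governed by the $p$-system with $\gamma>1$, in a tube closed by a wall at one end and by a piston at the other. We prove that the piston alone can bring the gas exactly to any prescribed state of rest, starting from data of arbitrarily large total variation. It can do so in any time longer than one acoustic crossing time of the final state. This threshold does not depend on the initial data and is half the control time of the linearized problem. It cannot be lowered among solutions that satisfy an Ole{\u\i}nik-type condition. The proof designs a strong leading shock that leaves no shock behind it, and controls its reflection from the wall by a forward-backward wavefront tracking scheme.
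\end{abstract}
\maketitle

\section{Introduction}
A piston pushed into a closed tube drives a shock toward the far wall. The shock is reflected there, comes back, and interacts with the other waves on its way; see \cite{CF,Dafermos}. It is much less clear that a piston can bring such a flow back to rest. Interactions with a shock emit waves of the opposite family, so new waves keep being sent toward the wall even if the piston absorbs everything that reaches it.

The direct problem, in which the piston motion is given, is well understood for data of small total variation \cite{Amadori}, and for large data when the adiabatic exponent $\gamma$ is close to $1$ \cite{NS}. For bounded solutions, see \cite{Takeno}. For fixed $\gamma>1$ and large data, whether the total variation stays finite is a long-standing problem; see \cite{BCZ}.

We study the inverse problem in which the final state is given and the piston motion is unknown. In the mass coordinate $x\in(0,1)$, the specific volume $v>0$ and the velocity $u$ satisfy
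\begin{equation}\label{eq:p}
\partial_tv-\partial_xu=0,\qquad \partial_tu+\partial_xp=0,\qquad p=v^{-\gamma},\quad\gamma>1.
\end{equation}
The mass of the gas and the constant in the pressure law have been normalized by rescaling. The piston is at $x=0$ and the wall is at $x=1$:
\begin{equation}\label{eq:bc}
u(0,t)=u_{\rm p}(t),\qquad u(1,t)=0.
\end{equation}
We write $U=(v,u)$ and $\Omega_T=(0,1)\times(0,T)$. The sound speed $c$ and the Riemann invariants $w,z$ are
\[
c(v)=\sqrt{-p'(v)},\qquad w=u+h,\qquad z=u-h,\qquad\text{where } h=\int_v^\infty c.
\]
Given an initial state $U_0$, a time $T$, and a state of rest $\Ub=(\bar v,0)$, we look for a piston speed $u_{\rm p}$ and a flow with $U(\cdot,0)=U_0$ and $U(\cdot,T)=\Ub$.

\begin{definition}[Entropy Solutions]\label{def:sol}
A function $U\in{\rm BV}(\Omega_T)$ with values in a compact subset of $\{v>0\}$ is an entropy solution on $\Omega_T$ if:
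\begin{enumerate}
\item[\rm(i)] $U$ is a weak solution of \eqref{eq:p}, and the trace of $u$ on $x=1$ vanishes;
\item[\rm(ii)] $\partial_t\eta(U)+\partial_xq(U)\le0$ in distributions, for every $C^2$ entropy pair $(\eta,q)$ on $\{v>0\}$ with $\eta$ convex.
\end{enumerate}
The initial state, the final state, and the piston speed are the corresponding traces. A state $U_0$ is \emph{admissible} if it is the initial state of an entropy solution on $\Omega_{T_0}$ for some $T_0>0$, however small.
\end{definition}

To discuss the minimal time we use an Ole{\u\i}nik-type condition:
\begin{equation}\label{eq:O}\tag{O}
\begin{gathered}
\text{for every $t_*\in(0,T]$ there are $K,\delta>0$ such that}\\
\partial_xw\le K\quad\text{and}\quad\partial_xz\le K\quad\text{in distributions on }(0,1)\times(t_*-\delta,t_*).
\end{gathered}
\end{equation}
This condition allows shocks of any strength, across which both $w$ and $z$ decrease. It also allows rarefaction waves centered at finitely many times.

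Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\gamma>1$, $\bar v>0$, $\Ub=(\bar v,0)$, and $\bar c=c(\bar v)$.
\begin{enumerate}
\item[\rm(i)] \textbf{Global exact controllability}{\rm :} Let $T>1/\bar c$, and let $U^0$ be an entropy solution on $\Omega_{T_0}$ for some $T_0>0$. Then there is an entropy solution $U$ on $\Omega_T$ that coincides with $U^0$ for small $t$ and satisfies $U(\cdot,T)=\Ub$. Thus the piston can steer every admissible state to $\Ub$ in time $T$. If $U^0$ is Lipschitz, then $U$ can be chosen to satisfy \eqref{eq:O}.

\smallskip
\item[\rm(ii)] \textbf{Minimal time}{\rm :} Let $T>0$, and let $U$ be an entropy solution on $\Omega_T$ that satisfies \eqref{eq:O} and $U(\cdot,T)=\Ub$. Then $U=\Ub$ for $x>\bar c\,(T-t)$. In particular, if $T<1/\bar c$, the initial state must already equal $\Ub$ on $(\bar c\,T,1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
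Admissibility involves no smallness. Every $U_0\in{\rm BV}(0,1)$ with $\inf v_0>0$ is admissible, provided that none of its jumps opens a vacuum:
\[
w(U_0(x-))>z(U_0(x+))\ \text{ for }0<x<1,\qquad w(U_0(1-))>0.
\]
This follows from the theorem of Bressan--Colombo \cite{BC95} (see also \cite{Lewicka}): BV data on the line whose jumps generate linearly stable Riemann solutions have a unique local-in-time BV solution. For \eqref{eq:p}, stability means that the reflection coefficients of two outgoing shocks have product less than one, and \eqref{eq:lin} below shows that each of them is less than one. One applies the theorem to an extension of $U_0$ with $v$ even and $u$ odd about $x=1$. The proof of Theorem~\ref{thm:main} does not use this remark.
\end{remark}

\begin{remark}
The system linearized at $\Ub$ needs the time $2/\bar c$ of a round trip. The gain of a factor two is a nonlinear effect, obtained with large piston speeds. As in \cite{Glass07,LiYu}, controllability means that an entropy solution joining the two states exists; we do not discuss uniqueness for a given $u_{\rm p}$. Part (ii) is proved only under \eqref{eq:O}. For Lipschitz data, the two parts together identify $1/\bar c$ as the exact threshold in that class.
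\end{remark}

Inverse piston problems have been studied mainly with a prescribed leading shock. Li--Wang \cite{LiWang} treated small piecewise smooth perturbations, and Hu--Li--Zhang \cite{HLZ} treated strong shocks with large variations of speed. Chen--Li--Pu--Zhang \cite{CLPZ} allowed shock speeds of small total variation, under a one-sided bound, in a gas at rest. Theorem~\ref{thm:main} shows that a piston program designed for a gas at rest can be run from any admissible state, after a fixed delay.

For a prescribed final state, the theory of small $C^1$ solutions is classical \cite{LiRao,Li}; with one control it gives the time $2/\bar c$. For entropy solutions, Bressan--Coclite \cite{BCo} showed that exact controllability fails for a class of genuinely nonlinear $2\times2$ systems. Glass \cite{Glass07,Glass14} proved it for the Euler equations with controls at both ends. With a control at one end, asymptotic stabilization was obtained in \cite{AM}. Li--Yu \cite{LiYu} proved one-sided exact null controllability when all the families traveling in one direction are linearly degenerate, which excludes \eqref{eq:p}. All these results on entropy solutions require initial data of small total variation.

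Our construction has three stages; the first two are shown in Fig.~\ref{fig}. We first launch a very strong leading shock into $U^0$ and adjust its strength so that both Riemann invariants behind it increase along it. The forward $1$-waves and backward $2$-waves that issue from it then spread, however large they are, and no shock is left behind. The difficulty is that the path of this shock depends on the variation of $U^0$ along the same path, which the BV norm does not control. We write the design rule as a planar dynamical system that nearly preserves area, and find a good path by averaging.

The leading shock is then reflected from the wall and runs into the $1$-rarefaction waves it has just emitted. These may be centered arbitrarily close to the wall. Their effect cannot be cancelled by rarefactions from the piston, which would focus when traced backward; this is the obstruction met in \cite{CLPZ,Glass07}. We use only compressions, which can always be traced back to the piston. Each rarefaction front triggers one compression front behind the reflected shock. That front goes to the wall, returns, and is absorbed. Sound behind a strong shock is much faster than the shock, so the round trip is too short for the compression to break. The gas is left exactly at rest, at high density, after an arbitrarily short time.

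Finally, a centered rarefaction lowers the density to the prescribed value. When the starting density is high, only the last crossing of the tube takes an appreciable time.

Several ingredients come from earlier work. The use of a strong shock as a control, and of compression waves to cancel the outcome of interactions, is due to Glass \cite{Glass07,Glass14}, in the spirit of Coron's return method \cite{Coron}. Forward-backward wavefront tracking from a shock is taken from \cite{CLPZ}, and the exchange of the roles of $x$ and $t$ from \cite{LiRao,LiYu}. Shock-free flows with monotone Riemann invariants go back to \cite{Lin}, and the spreading estimate in Lemma~\ref{lem:spread} is a simple case of those of Glimm--Lax \cite{GL}.

\smallskip
The paper is arranged as follows. In \S\ref{sec:waves} we collect the properties of strong shocks that we need. The leading shock is designed in \S\ref{sec:leading}. In \S\ref{sec:algorithm} we describe the wavefront tracking algorithm, and in \S\ref{sec:valid} we show that fronts of the same family never meet. Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}. The appendix treats the final expansion.

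\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95]
\draw (0,5.3)--(0,0)--(8,0)--(8,5.3);
\node[below] at (0,0) {piston};
\node[below] at (8,0) {wall};
\draw[very thick] (0,0.4)--(8,3.6)--(0,4.8);
\draw[dashed] (7.5,3.4)--(4.75,4.0875);
\draw[dashed] (4,2)--(0,3);
\draw (6,2.8)--(0,1.3);
\draw (4.75,4.0875)--(0,2.9);
\draw (1.5,4.575)--(0,4.2);
\draw (4.75,4.0875)--(8,4.25);
\draw[dashed] (8,4.25)--(1.5,4.575);
\node at (6,1.1) {$U^0$};
\node at (2.6,1.1) {$\Sigma$};
\node at (3.6,3) {I};
\node at (5.5,4.9) {II};
\node at (0.6,5) {$\RR$};
\node[right] at (8,3.6) {$t_{\rm w}$};
\node[left] at (0,4.8) {$t_{\rm p}$};
\end{tikzpicture}
\caption{The leading shock $\Sigma$ and the reflected shock $\RR$, with weak $1$-fronts (dashed) and $2$-fronts (solid). Time runs upward.}
\label{fig}
\end{figure}

\section{Wave Curves and Strong Shocks}\label{sec:waves}
We write $X\asymp Y$ if $X/Y$ is bounded above and below by positive constants. States are also labeled by $(w,z)$. As a function of $h=(w-z)/2$, the sound speed is
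\[
c=\hat c(h)={\rm const}\cdot h^d,\qquad d=\frac{\gamma+1}{\gamma-1}>1.
\]
Moreover, $\dd p=c\,\dd h$ and $\dd v=-\dd h/c$. Smooth solutions satisfy $\partial_tw+c\,\partial_xw=0$ and $\partial_tz-c\,\partial_xz=0$.

\subsection{Weak fronts}
Brackets denote the right value minus the left value. For any entropy pair, $\dd q=c\,\dd\eta$ along the curves $z={\rm const}$, and $\dd q=-c\,\dd\eta$ along the curves $w={\rm const}$. Suppose that two states in a compact set differ only in $w$ (respectively, only in $z$) by an amount $\alpha$. If $\sigma$ is the value of $c$ (respectively, of $-c$) at one of them, then
\begin{equation}\label{eq:weak}
\big|\sigma[\eta]-[q]\big|\le C\alpha^2.
\end{equation}
This includes the pairs $\pm(v,-u)$ and $\pm(u,p)$.

\subsection{Shocks}
The subscripts $a$ and $b$ refer to the states ahead of and behind a shock, so that $h_a<h_b$. Put
\[
\varphi=\sqrt{(p_b-p_a)(v_a-v_b)},\qquad s=\frac{\varphi}{v_a-v_b}\in(c_a,c_b).
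\]
A $2$-shock has speed $s$ and $u_b-u_a=\varphi$. A $1$-shock has speed $-s$ and $u_a-u_b=\varphi$. The Cauchy--Schwarz inequality gives $\varphi\ge h_b-h_a$, so $w$ and $z$ both decrease from left to right across a shock.

These shocks satisfy $\sigma[\eta]-[q]\ge0$ for every convex entropy, where $\sigma=\pm s$. Indeed, fix the left state $U_l$ and let the right state $U_r$ move away from it along the shock curve. Then $\sigma$ decreases, and
\[
\dd\big(\sigma[\eta]-[q]\big)=-\big(\eta(U_l)-\eta(U_r)-D\eta(U_r)(U_l-U_r)\big)\,\dd\sigma.
\]
Differentiating $\varphi^2$ gives
\begin{equation}\label{eq:dphi}
2s\,\dd\varphi=\Big(c_b+\frac{s^2}{c_b}\Big)\dd h_b-\Big(c_a+\frac{s^2}{c_a}\Big)\dd h_a.
\end{equation}

\begin{lemma}\label{lem:size}
Every shock satisfies $s^2\le c_ac_b\,h_b/h_a$. If $\varphi\ge h_a$, then
\[
h_b\asymp\varphi^{1-1/\gamma}h_a^{1/\gamma},\qquad s\asymp\varphi/v_a,
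\]
with constants that depend only on $\gamma$.
\end{lemma}

\begin{proof}
With $R=v_a/v_b>1$, we have $h_b/h_a=R^{(\gamma-1)/2}$ and
\[
\frac{s^2}{c_ac_b}=\frac{h_b}{h_a}\cdot\frac{1-R^{-\gamma}}{\gamma(1-R^{-1})},\qquad
\frac{\varphi^2}{h_a^2}={\rm const}\cdot(R^\gamma-1)(1-R^{-1}).
\]
The first claim follows from Bernoulli's inequality. If $\varphi\ge h_a$, then $R$ is bounded away from $1$. Hence $\varphi/h_a\asymp R^{\gamma/2}$ and $v_a-v_b\asymp v_a$.
\end{proof}

The next lemma will be used on the leading shock.

\begin{lemma}\label{lem:lead}
Given $h_a>0$ and $\varphi>0$, there is a unique $h_b>h_a$. It is a smooth function of $(h_a,\varphi)$, and
\[
0<\frac{\partial h_b}{\partial h_a}\le\frac{2h_b}{h_a},\qquad 0<\frac{\partial h_b}{\partial\varphi}\le\frac{2s}{c_b}.
\]
\end{lemma}

\begin{proof}
For fixed $h_a$, the quantity $\varphi$ increases from $0$ to $\infty$ with $h_b$. The bounds follow from \eqref{eq:dphi}, the inequality $c_a<s$, and Lemma~\ref{lem:size}.
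\end{proof}

On the reflected shock we prescribe the state behind and solve for $w$ ahead.

\begin{lemma}\label{lem:refl}
Given a state $(w_b,z_b)$ and a number $z_a>z_b$, there is a unique $w_a$ such that $(w_a,z_a)$ and $(w_b,z_b)$ are the states ahead of and behind a $1$-shock. It depends smoothly on $(z_a,w_b,z_b)$. Moreover, $\dd w_a\ge0$ whenever
\[
\dd z_a\le0,\qquad \dd z_b\le0,\qquad \dd w_b\ge\frac{h_b}{h_a}\,|\dd z_a|.
\]
\end{lemma}

\begin{proof}
We must solve $z_a+h_a-u_b-\varphi=0$ for $h_a\in(0,h_b)$. The left side has a positive derivative in $h_a$ and ranges from $-\infty$ to $z_a-z_b>0$. This gives existence, uniqueness, and smoothness. Inserting $\dd\varphi=\dd u_a-\dd u_b$ in \eqref{eq:dphi}, we obtain
\begin{equation}\label{eq:lin}
\frac{(c_a+s)^2}{c_a}\dd w_a=\frac{(c_b+s)^2}{c_b}\dd w_b-\frac{(c_b-s)^2}{c_b}\dd z_b+\frac{(s-c_a)^2}{c_a}\dd z_a.
\end{equation}
The coefficient of $\dd w_b$ is at least $c_b$. By Lemma~\ref{lem:size}, the coefficient of $\dd z_a$ is at most $s^2/c_a\le c_bh_b/h_a$. The last claim follows.
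\end{proof}

\section{Design of the Leading Shock}\label{sec:leading}
Let $U^0$ be an entropy solution on $\Omega_{T_0}$, and put $\theta=T_0/4$. Extend $U^0$ to $(0,2)\times(0,T_0)$ with $v$ even and $u$ odd about $x=1$. The two traces on $x=1$ agree, so the extension is a BV weak solution that satisfies all the entropy inequalities. Let $\KK\subset\{v>0\}$ be a compact convex set that contains its values.

Let $0<\eps<\min\{1,\theta\}$. Denote by $f^\eps(x,t)$ the mollification of $f$ by a standard rescaled kernel supported in the square $Q=(x,x+\eps)\times(t,t+\eps)$. Then $U^\eps:=(U^0)^\eps$ is smooth on $[0,1]\times[0,3\theta]$ and takes values in $\KK$. By Poincar\'e's inequality,
\[
|\nabla U^\eps(x,t)|+\eps^{-3}\int_Q|U^0-U^\eps(x,t)|\le C\eps^{-2}|DU^0|(Q).
\]
Mollifying the measure $|DU^0|$ with a wider kernel therefore gives a smooth function $g=g_\eps\ge0$ such that, for every $C^1$ function $f$,
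\begin{equation}\label{eq:g}
|\partial_xU^\eps|+|\partial_tU^\eps|\le g,\qquad \big|f(U^0)^\eps-f(U^\eps)\big|\le C_f\,\eps\,g,\qquad \iint g\le M.
\end{equation}
Here $C_f$ and $M$ are independent of $\eps$.

The velocity behind the leading shock will be close to a large parameter $\Lambda$. We set
\[
H=\Lambda^{1-1/\gamma}.
\]
From here to the end of \S\ref{sec:valid}, the constants $C$ and those implied by $\asymp$ depend only on $\gamma$, $U^0$, and $\theta$. The constants $C_\Lambda$ may also depend on $\Lambda$. No constant, and no lower bound imposed on $\Lambda$, depends on $\eps$.

\begin{proposition}\label{prop:leading}
If $\Lambda$ is large, then for every $\eps$ there are a smooth curve $\Sigma=\{t=\tau(x):0\le x\le1\}$ and smooth \emph{nondecreasing} functions $w_\Sigma,z_\Sigma$ on $[0,1]$ with the following properties{\rm :}
\begin{enumerate}
\item[\rm(i)] $U^\eps(x,\tau(x))$ and $(w_\Sigma(x),z_\Sigma(x))$ are the states ahead of and behind a $2$-shock of speed $1/\tau'(x)${\rm ;}
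\item[\rm(ii)] $\theta<\tau(0)<2\theta$, $\;1/\tau'\asymp\Lambda$, $\;w_\Sigma-z_\Sigma\asymp H$, and $|w_\Sigma-\Lambda|+|z_\Sigma-\Lambda|\le CH${\rm ;}
\item[\rm(iii)] $\int_0^1g(x,\tau(x))\,\dd x\le C$ and $z_\Sigma'(x)\le CH\,g(x,\tau(x))$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1. The design rule.} Let $U_a\in\KK$, and let $u_b$ satisfy $\Lambda/2\le u_b-u_a\le2\Lambda$. These data determine a $2$-shock. By Lemma~\ref{lem:size},
\[
h_b\asymp H,\qquad s\asymp\Lambda,\qquad c_b\asymp H^d=\Lambda^{1+1/\gamma}.
\]
For large $\Lambda$ we have $2s/c_b\le\frac12$, and Lemma~\ref{lem:lead} gives
\begin{equation}\label{eq:dh}
|\dd h_b|\le C_0H\,|\dd U_a|+\tfrac12|\dd u_b|,
\end{equation}
where $C_0$ depends only on $\gamma$ and $\KK$. Since $1/s=(v_a-v_b)/(u_b-u_a)$ and $|\dd v_b|=|\dd h_b|/c_b$, we also have, at fixed $u_b$,
\begin{equation}\label{eq:ds}
\Big|\frac{\partial(1/s)}{\partial U_a}\Big|\le\frac C\Lambda.
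\end{equation}

Put $N=1+4M/\theta$, and take $u_b=\Lambda+2C_0H\omega$ with $0\le\omega\le2N$. Since $H=o(\Lambda)$, the condition on $u_b-u_a$ holds for large $\Lambda$. Let $s(x,t,\omega)$ be the shock speed that corresponds to this $u_b$ and to $U_a=U^\eps(x,t)$. Consider the system
\begin{equation}\label{eq:ode}
\frac{\dd\tau}{\dd x}=\frac1{s(x,\tau,\omega)},\qquad\frac{\dd\omega}{\dd x}=g(x,\tau),
\end{equation}
with $(\tau,\omega)(0)$ in the box $B=(\theta,2\theta)\times(0,N)$. We follow each trajectory until $x=1$ or $\omega=2N$. For large $\Lambda$ it satisfies $\tau'\le1$ and $\tau<3\theta$.

\medskip\noindent
\textit{Step 2. Some trajectory has $\omega<2N$ on $[0,1]$.} The second component of \eqref{eq:ode} does not depend on $\omega$. By \eqref{eq:g} and \eqref{eq:ds}, the divergence of the vector field in the $(\tau,\omega)$-plane is therefore at most $Cg/\Lambda$ in absolute value. Along a trajectory, $\int g\,\dd x\le2N$. By Liouville's formula, the Jacobian of the flow is at least $\ee^{-2CN/\Lambda}\ge\frac12$ for large $\Lambda$.

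Suppose that every trajectory reaches $\omega=2N$. Then $\int g\,\dd x\ge N$ along each of them. Integrate this inequality over $B$, and for each $x$ change variables by the flow, restricted to the trajectories that have not yet stopped. We obtain
\[
\theta N^2\le2\int_0^1\!\!\int_0^{2N}\!\!\int_\theta^{3\theta}g(x,t)\,\dd t\,\dd\omega\,\dd x\le4NM.
\]
This contradicts the choice of $N$.

\medskip\noindent
\textit{Step 3. Monotonicity.} Take a trajectory given by Step~2, and put $w_\Sigma=u_b+h_b$ and $z_\Sigma=u_b-h_b$ along it. We have $|\frac{\dd}{\dd x}U^\eps(x,\tau(x))|\le g$ and $u_b'=2C_0Hg$. So \eqref{eq:dh} gives $|h_b'|\le u_b'$, and both $w_\Sigma'$ and $z_\Sigma'$ lie in $[0,4C_0Hg]$. The remaining assertions follow from Step~1 and $\omega<2N$.
\end{proof}

\section{A Forward-Backward Wavefront Tracking Algorithm}\label{sec:algorithm}
We now construct a piecewise constant approximate solution above $\Sigma$. In this section and the next, $y=1-x$ is the distance to the wall, and ``above'' means ``later in time''. The leading shock reaches the wall at time $t_{\rm w}=\tau(1)$.

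\subsection{The states along the two shocks}
Put $h_*=\frac14\min(w_\Sigma-z_\Sigma)\asymp H$ and
\[
Z_j=z_\Sigma(1)-j\eps h_*.
\]
Let $J$ be the largest index with $Z_J>z_\Sigma(0)$, and let $J=0$ if there is none. By Proposition~\ref{prop:leading}, $J\eps\le C$. Choose $0=e_0<e_1<\dots<e_J<e_{J+1}=1$ with $z_\Sigma(1-e_j)=Z_j$ for $j\le J$. We replace $z_\Sigma$ by the step function equal to $Z_j$ for $e_j<y<e_{j+1}$. We replace $w_\Sigma$ by a step function in the same way, with steps of size $\eps h_*$. Each step function exceeds the original function by an amount in $[0,\eps h_*]$. Hence the discretized states have $h\ge h_*$.

The state $(w_\Sigma(1),z_\Sigma(1))$ moves toward the wall with velocity $\asymp\Lambda$. It is therefore the state ahead of a unique $1$-shock with a state of rest $(w,z)=(W,-W)$ behind it. By Lemma~\ref{lem:size},
\[
W\asymp\Lambda^{1-1/\gamma}H^{1/\gamma}=\Lambda^{1-1/\gamma^2}.
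\]
Set $W_j=W\ee^{j\eps}$. Since $J\eps\le C$, we have $W_j\asymp W$ for $0\le j\le J$.

For $0\le k\le j\le J$, let $w_{j,k}$ be the value of $w_a$ given by Lemma~\ref{lem:refl} for
\[
z_a=Z_j,\qquad(w_b,z_b)=(W_j,-W_k).
\]
The lemma applies because $Z_j>0$. Let $s_{j,k}$ be the absolute value of the speed of this shock. Note that $w_{0,0}=w_\Sigma(1)$.

\begin{lemma}\label{lem:table}
The numbers $w_{j,k}$ are nondecreasing in $j$ and in $k$, with increments at most $C_\Lambda\eps$. Moreover,
\[
h_*\le\tfrac12(w_{j,k}-Z_j)\le CH,\qquad s_{j,k}\asymp\Lambda^{1+2/\gamma}.
\]
\end{lemma}

\begin{proof}
We argue by induction from $(0,0)$, where $h_a\ge h_*$. Increasing $k$ only decreases $z_b$, so $w_a$ and $h_a$ do not decrease, by Lemma~\ref{lem:refl}.

To increase $j$, follow the path $z_a=Z_j-rh_*$, $w_b=W_j\ee^r$, $z_b=-W_k$ for $0\le r\le\eps$. On this path $h_b\le w_b$, because $k\le j$. As long as $h_a\ge h_*$,
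\[
\frac{\dd w_b}{\dd r}=w_b\ge\frac{h_b}{h_a}\,h_*=\frac{h_b}{h_a}\Big|\frac{\dd z_a}{\dd r}\Big|.
\]
By Lemma~\ref{lem:refl}, $w_a$ does not decrease. Hence $h_a=(w_a-z_a)/2$ increases, and the bound $h_a\ge h_*$ persists. The increments are $O(\eps)$ because $w_a$ is smooth and, for fixed $\Lambda$, its arguments stay in a compact subset of its domain.

Finally, $h_a<h_b\asymp W$, $|u_b|\le CW$, and $W=o(\Lambda)$. Thus $\varphi=Z_j+h_a-u_b\asymp\Lambda$ and $\varphi\ge h_a$. Lemma~\ref{lem:size} gives $h_a\asymp W^\gamma\Lambda^{1-\gamma}\asymp H$, and then $s_{j,k}\asymp\Lambda H^{2/(\gamma-1)}=\Lambda^{1+2/\gamma}$.
\end{proof}

\subsection{Construction of the approximate solutions}
A weak $1$-front is a polygonal line across which only $z$ jumps. A weak $2$-front is one across which only $w$ jumps. Each weak front travels with the characteristic speed, $-c$ or $c$, of the state above it. In the $(y,t)$-plane, $1$-fronts have slope $\dd t/\dd y=1/c$ and $2$-fronts have slope $-1/c$. When a $1$-front meets a $2$-front they cross, and each keeps the two values of its own Riemann invariant.

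The reflected shock $\RR$ is a polygonal line $y=Y(t)$ that starts at $(y,t)=(0,t_{\rm w})$. It reaches the piston at a time $t_{\rm p}$, after which we set $Y=1$. Region~I lies between $\Sigma$ and $\RR$, and Region~II lies above $\RR$.

\smallskip
\textit{Region I is built in the direction of increasing $y$.} The states along $\Sigma$ are the step functions defined above. The $j$-th $1$-front issues from the point $y=e_j$ of $\Sigma$; it has $z=Z_{j-1}$ above it and $z=Z_j$ below it. A $2$-front issues from each jump point of the discretized $w_\Sigma$ and is traced backward in time. It has the larger value of $w$ above it. Fronts stop when they reach $\RR$ or the piston.

\smallskip
\textit{Region II is built in the direction of increasing $t$.} We unfold it across the wall to $\{|y|<Y(t)\}$, with $v$ even and $u$ odd in $y$. The $j$-th $2$-front issues from $\RR$, has $w=W_j$ above it and $w=W_{j-1}$ below it, and runs until it reaches $y=-Y(t)$. Its mirror image is the $j$-th $1$-front of Region~II. All states have the form $(W_j,-W_k)$, and $u=0$ on the wall by symmetry.

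\smallskip
\textit{The reflected shock carries two counters $j\ge k$, which start from zero.} It moves with speed $\dot Y=s_{j,k}$, and has the state $(w_{j,k},Z_j)$ ahead and the state $(W_j,-W_k)$ behind. The counters change in two cases.

\smallskip
\textit{Case 1. The $(j+1)$-th $1$-front of Region I reaches $\RR$.} It is absorbed, $j$ is increased by one, and the next $2$-front is emitted into Region~II.

\smallskip
\textit{Case 2. The $(k+1)$-th $1$-front of Region II reaches $\RR$.} It is absorbed, and $k$ is increased by one.

\smallskip
The two cases may occur together. The resulting jump of $w_{j,k}$, if it is not zero, is emitted into Region~I as a $2$-front traced backward in time. By Lemma~\ref{lem:table}, this front also has the larger value of $w$ above it.

The two constructions are advanced together. When $\RR$ has been built up to the point $(Y(t),t)$, Region~I is known for $y\le Y(t)$, and Region~II is known up to time $t$. We prolong $\RR$ and all the fronts until the next crossing, emission, or absorption. A new front in Region~I lies at larger $y$, and a new front in Region~II lies at later times. So nothing already built is altered.

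Each of the two cases occurs at most $J$ times, so the number of fronts is finite. Two fronts of different families cross at most once. The algorithm therefore ends after finitely many steps, provided that $h$ stays positive, no front returns to $\Sigma$, and no two fronts of the same family meet.

\section{Validity of the Construction}\label{sec:valid}
Four speeds occur, and each is much larger than the previous one when $\Lambda$ is large:
\[
\sigma_0=\Lambda,\qquad\sigma_1=\Lambda^{1+1/\gamma},\qquad\sigma_2=\Lambda^{1+2/\gamma},\qquad\sigma_3=\Lambda^{1+2/\gamma+1/\gamma^2}.
\]
The shocks $\Sigma$ and $\RR$ have speeds $\asymp\sigma_0$ and $\asymp\sigma_2$. The sound speed in Region~II is $\asymp W^d\asymp\sigma_3$. The next lemma shows that the sound speed in Region~I is $\asymp\sigma_1$. Each lemma below is applied up to the first point at which the algorithm could fail.

\subsection{The fronts in Region I spread}
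\begin{lemma}\label{lem:I}
In Region~I, $h_*\le h\le CH$. No front returns to $\Sigma$, and no two fronts of the same family meet.
\end{lemma}

\begin{proof}
The states adjacent to $\Sigma$ and to $\RR$ have $h\ge h_*$. Any other new state arises between two fronts that leave a crossing point or a common point of $\Sigma$. It lies above the $2$-front and below the $1$-front, so it has the larger value of $w$ and the smaller value of $z$. Its value of $h$ thus exceeds those of its neighbors, and the lower bound follows by induction. For the upper bound, $z\ge Z_J\ge\Lambda-CH$ and $w\le\max w_{j,k}\le\Lambda+CH$.

The slopes of the fronts are at most $C/\sigma_1$ in absolute value, while $\Sigma$ has slope $\dd t/\dd y\le-1/(C\sigma_0)$. Hence no front returns to $\Sigma$.

Suppose that two fronts of the same family meet at a point, with $y$ minimal. The fronts that arrive at this point from smaller $y$ are straight near it, and their slopes decrease from bottom to top. So all the $1$-fronts among them lie below all the $2$-fronts, and two fronts of the same family arrive with no front between them.

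If these are $1$-fronts, the state above the upper one has the same $w$ and a larger $z$ than the state above the lower one. It has a smaller $c$, so the upper front has the larger slope $1/c$. If they are $2$-fronts, the state above the upper one has the same $z$ and a larger $w$. It has a larger $c$, so the upper front again has the larger slope $-1/c$. In both cases the fronts diverge, which is a contradiction.
\end{proof}

Let $y=Y_j(t)$ be the $j$-th $1$-front of Region~I. It leaves $\Sigma$ at a time $\alpha_j$. If it reaches $\RR$, we denote the point of arrival by $(y_j,\beta_j)$.

\begin{lemma}\label{lem:spread}
At almost every time at which both fronts exist,
\begin{equation}\label{eq:spread}
\dot Y_{j+1}-\dot Y_j\ge\eps\sigma_1/C.
\end{equation}
If both fronts reach $\RR$, then
\begin{equation}\label{eq:gap}
y_{j+1}-y_j\ge\eps\,y_j/C.
\end{equation}
\end{lemma}

\begin{proof}
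We have $Y_j(t)<Y_{j+1}(t)$, and the horizontal segment between the two fronts lies in Region~I. As $y$ increases along this segment, every $2$-front is crossed from below to above, so $w$ does not decrease. The values of $z$ above the two fronts are $Z_{j-1}$ and $Z_j=Z_{j-1}-\eps h_*$. Hence $h$ above front $j+1$ exceeds $h$ above front $j$ by at least $\eps h_*/2$. Since $\hat c'(h)\asymp\sigma_1/H$, we obtain \eqref{eq:spread}.

If both fronts reach $\RR$, then $\alpha_{j+1}<\alpha_j<t_{\rm w}<\beta_j<\beta_{j+1}$. Integrating \eqref{eq:spread} over $(\alpha_j,\beta_j)$ gives
\[
y_{j+1}-y_j\ge Y_{j+1}(\beta_j)-Y_j(\beta_j)\ge\eps\sigma_1(\beta_j-\alpha_j)/C.
\]
On the other hand, $\Sigma$ covers the distance $e_j$ in the time $t_{\rm w}-\alpha_j$. Therefore
\[
y_j\le e_j+C\sigma_1(\beta_j-\alpha_j)\le C\sigma_0(t_{\rm w}-\alpha_j)+C\sigma_1(\beta_j-\alpha_j)\le C\sigma_1(\beta_j-\alpha_j).
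\]
The two inequalities give \eqref{eq:gap}.
\end{proof}

\subsection{The fronts in Region II have no time to meet}
\begin{lemma}\label{lem:II}
If $\Lambda$ is large, no two fronts of the same family meet in Region~II or on its boundary.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider two consecutive $2$-fronts, with indices $j$ and $j+1$. Front $j$ starts at $(y_j,\beta_j)$, at distance $2y_j$ from the boundary $y=-Y(t)$. It moves with speed at least $\sigma_3/C$, while that boundary recedes with speed at most $C\sigma_2$. So front $j$ exists for a time at most $Cy_j/\sigma_3$.

By \eqref{eq:gap}, we have $\beta_{j+1}-\beta_j\ge\eps y_j/(C\sigma_2)$. If front $j$ still exists when front $j+1$ is emitted, it is therefore ahead by a distance at least
\begin{equation}\label{eq:lead}
\frac{\sigma_3}{C\sigma_2}\,\eps y_j.
\end{equation}
At a later time, the states above the two fronts are $(W_j,-W_{k'})$ and $(W_{j+1},-W_k)$. Here $k'\ge k$, because on a horizontal line one passes from front $j+1$ to front $j$ by crossing $1$-fronts from below to above. The distance between the two fronts thus decreases at a rate at most
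\[
\hat c\Big(\frac{W_{j+1}+W_k}2\Big)-\hat c\Big(\frac{W_j+W_k}2\Big)\le C\eps\sigma_3.
\]
During the lifetime of front $j$, the distance decreases by at most $C\eps y_j$. This is less than \eqref{eq:lead} for large $\Lambda$, since $\sigma_3/\sigma_2=\Lambda^{1/\gamma^2}$.
\end{proof}

The algorithm is therefore well defined. Let $V^\eps$ be equal to $U^\eps$ below $\Sigma$ and to the piecewise constant function just constructed above $\Sigma$.

\begin{proposition}\label{prop:bounds}
If $\Lambda$ is large, then for every $\eps$ the function $V^\eps$ is defined on $\Omega_{T_0}$ and has the following properties{\rm :}
\begin{enumerate}
\item[\rm(i)] its values lie in a compact subset of $\{v>0\}$ independent of $\eps$, and $|DV^\eps|(\Omega_{T_0})\le C_\Lambda${\rm ;}
\item[\rm(ii)] each weak front has strength at most $C_\Lambda\eps$, and the sum of the strengths is at most $C_\Lambda${\rm ;}
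\item[\rm(iii)] for $t>3\theta$, it is a constant state with $u=0$ and $h\asymp\Lambda^{1-1/\gamma^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The fronts issuing from $\Sigma$ have total strength at most $CH$. So do the $2$-fronts that $\RR$ emits into Region~I, because $w_{j,k}$ is monotone. The fronts in Region~II have total strength at most $CW$. Together with Lemma~\ref{lem:table}, this gives (ii). All fronts and both shocks have bounded length, so (i) follows from (ii), \eqref{eq:g}, and the bounds on the states.

No front is emitted after time $t_{\rm p}$. All fronts have left Region~II by the time
\[
t_{\rm p}+C/\sigma_3\le2\theta+C/\sigma_0+C/\sigma_2+C/\sigma_3<3\theta.
\]
The remaining state is $(W_j,-W_j)$, where $j$ is the final value of the first counter. This gives (iii).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Convergence}
We now fix $\Lambda$ and let $\eps\to0$.

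\begin{proposition}\label{prop:stop}
For every large $\Lambda$, there is an entropy solution on $\Omega_{T_0}$ that equals $U^0$ for $t<\theta$ and is a constant state with $u=0$ and $h\asymp\Lambda^{1-1/\gamma^2}$ for $t>3\theta$. If $U^0$ is Lipschitz, then $\partial_xw$ and $\partial_xz$ are bounded above in the sense of distributions.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bounds}, a subsequence of $V^\eps$ converges in $L^1$ to some $U\in{\rm BV}(\Omega_{T_0})$ with values in a compact subset of $\{v>0\}$. The limit has the stated form for $t<\theta$ and for $t>3\theta$.

Let $(\eta,q)$ be a convex entropy pair, possibly $\pm(v,-u)$ or $\pm(u,p)$. Let $0\le\psi\in C^1_c(\Omega_{T_0})$, and consider
\[
I^\eps=\iint\big(\eta(V^\eps)\,\partial_t\psi+q(V^\eps)\,\partial_x\psi\big)\,\dd x\,\dd t.
\]
Below $\Sigma$, replace $\eta(U^\eps)$ and $q(U^\eps)$ by $\eta(U^0)^\eps$ and $q(U^0)^\eps$. By \eqref{eq:g}, this changes $I^\eps$ by $O(\eps)$. The new functions satisfy the entropy inequality pointwise. We integrate by parts there and in each constant region, which leaves three kinds of boundary terms.
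\begin{itemize}
\item On $\Sigma$, they differ by $O(\eps)$ from those of the exact shock in Proposition~\ref{prop:leading}(i). Below $\Sigma$ this follows from \eqref{eq:g} and Proposition~\ref{prop:leading}(iii). Above $\Sigma$ it follows from the size of the steps.
\item On $\RR$, they are those of an exact shock.
\item On the weak fronts, they add up to $O(\eps)$, by \eqref{eq:weak} and Proposition~\ref{prop:bounds}(ii).
\end{itemize}
Exact shocks contribute nonnegative terms, so $\liminf I^\eps\ge0$. Hence $U$ is a weak solution and satisfies the entropy inequalities.

For the pairs $\pm(v,-u)$, we may repeat the computation with $\psi$ not vanishing on $x=1$. The additional term involves the velocity of $V^\eps$ on the wall. This velocity is zero for $t>t_{\rm w}$. For $t<t_{\rm w}$ it is $u^\eps(1,t)$, which tends to zero in $L^1$ because the trace of $u^0$ vanishes. Thus $\iint(v\,\partial_t\psi-u\,\partial_x\psi)=0$ for such $\psi$, and the trace of $u$ on $x=1$ is zero.

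Finally, suppose that $U^0$ is Lipschitz. Then $g$ is bounded uniformly in $\eps$, and Proposition~\ref{prop:leading}(iii) gives $e_{j+1}-e_j\ge\eps/C_\Lambda$ for $1\le j<J$. By \eqref{eq:spread}, the $1$-fronts of Region~I stay at least this far apart. Across each of them $z$ increases with $x$ by $\eps h_*$. Across all the other fronts and both shocks, neither $w$ nor $z$ increases with $x$. At a fixed time, the increments of $w$ and $z$ over $(x,x')$ are therefore at most $C_\Lambda(x'-x+\eps)$. The last claim follows in the limit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
Restricting $U^0$ if necessary, we may assume that $T_0<T-1/\bar c$. Proposition~\ref{prop:stop} leads at time $T_0$ to a state of rest with $h=W_\infty$, and $W_\infty\to\infty$ as $\Lambda\to\infty$. Choose $\Lambda$ so large that $W_\infty>h(\bar v)$ and
\[
T_0+\frac1{\hat c(W_\infty)}+\frac{d\,\bar v}{W_\infty}+\frac1{\bar c}<T.
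\]
For $t>T_0$, continue with the solution of Lemma~\ref{lem:expand}, shifted in time. The result is an entropy solution on $\Omega_T$ that equals $\Ub$ near $t=T$. It is Lipschitz on $\{t\ge t_1\}$ for every $t_1>T_0$. Hence it satisfies \eqref{eq:O} when $U^0$ is Lipschitz. \qed

\subsection{Proof of Theorem \ref{thm:main}(ii)}
Put $\xi=x-1$, and extend $U$ to $|\xi|<1$ with $v$ even and $u$ odd. The extension has no jump at $\xi=0$ and satisfies \eqref{eq:O}. Since $U$ is a BV weak solution, the map $t\mapsto U(\cdot,t)$ is continuous from $[0,T]$ into $L^1$. In particular, the bounds in \eqref{eq:O} hold at every time in $(t_*-\delta,t_*]$. We must show that $U=\Ub$ in the triangle
\[
\Delta=\{|\xi|<1-\bar c\,(T-t)\}.
\]

\medskip\noindent
\textit{Step 1. A nonnegative potential.} Let $\bar p=p(\bar v)$, and define
\[
P(\xi,t)=\int_t^T(p-\bar p)\,\dd t',\qquad X(\xi,t)=-\int_t^Tu\,\dd t'.
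\]
By \eqref{eq:p} and $U(\cdot,T)=\Ub$, these functions are Lipschitz, with $\partial_\xi P=u$ and $\partial_\xi X=v-\bar v$. By the convexity of $p$,
\[
(\partial_t\pm\bar c\,\partial_\xi)(P\mp\bar cX)=-\big(p-\bar p+\bar c^2(v-\bar v)\big)\le0.
\]
Both $P$ and $X$ vanish at $t=T$. Hence $P\mp\bar cX\ge0$ in $\Delta$, and so $P\ge0$ in $\Delta$.

\medskip\noindent
\textit{Step 2. Uniform smallness.} Fix $R<1$ and $\lambda>\bar c$, and put
\begin{gather*}
\eta=\frac{u^2}2+\int_{\bar v}^v(\bar p-p),\qquad q=u\,(p-\bar p),\\
\zeta=\big(R-\lambda(T-t)-|\xi|\big)_+,\qquad E(t)=\int\zeta\,\eta(U)\,\dd\xi.
\end{gather*}
Let $t_*$ be the smallest time in $[0,T]$ such that $E=0$ on $[t_*,T]$. Suppose that $t_*>0$. Then $I=\{|\xi|\le R-\lambda(T-t_*)\}$ is an interval of positive length, and $I\times\{t_*\}\subset\Delta$. On $I$ we have $U(\cdot,t_*)=\Ub$ and $P(\cdot,t_*)=0$.

By Step~1, $P(\cdot,t_*)$ has a local minimum at each endpoint of $I$. Since $\partial_\xi P=u$, the function $u=(w+z)/2$ does not jump downward there. By \eqref{eq:O}, $w$ and $z$ can only jump downward, so neither of them jumps. Thus $U(\cdot,t_*)$ is continuous, with value $\Ub$, at every point of the closed interval $I$.

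For $t$ slightly less than $t_*$ and small $r>0$, condition \eqref{eq:O} gives
\[
\frac1r\int_\xi^{\xi+r}w(\cdot,t)-Kr\le w(\xi,t)\le\frac1r\int_{\xi-r}^\xi w(\cdot,t)+Kr,
\]
and the same holds for $z$. Letting first $t\uparrow t_*$ and then $r\to0$, we conclude that
\[
m(t):=\sup_I|U(\cdot,t)-\Ub|\to0\qquad\text{as }t\uparrow t_*.
\]

\medskip\noindent
\textit{Step 3. The dissipation is controlled by the energy.} By the chain rule for BV functions \cite{Volpert,Dafermos}, the measure $\partial_t\eta(U)+\partial_\xi q(U)$ is concentrated on the jump set of $U$. Its density there, per unit time, is $-(\sigma[\eta]-[q])=O(|[w]|^3+|[z]|^3)$. Since $E(t_*)=0$, for $t<t_*$ we obtain
\begin{equation}\label{eq:E}
E(t)\le\int_t^{t_*}\Big(C\sum_{\rm jumps}\zeta\,\big(|[w]|^3+|[z]|^3\big)-\int(\eta\,\partial_t\zeta+q\,\partial_\xi\zeta)\,\dd\xi\Big)\dd t'.
\end{equation}
Let $a=w-w(\Ub)$ at a fixed time. By \eqref{eq:O}, the positive part of the measure $\partial_\xi(a^3)$ is at most $3Ka^2\,\dd\xi$. Also $\int\zeta\,\partial_\xi(a^3)=-\int a^3\partial_\xi\zeta\,\dd\xi$, which then bounds the negative part. At each jump, $|[a]|^3\le4|[a^3]|$. Therefore
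\[
\sum_{\rm jumps}\zeta\,|[w]|^3\le12K\int\zeta a^2\,\dd\xi+4\int|\partial_\xi\zeta|\,|a|^3\,\dd\xi,
\]
and the same holds for $z$.

For $t'<t_*$, the support of $\zeta(\cdot,t')$ lies in $I$. There $\eta\asymp|U-\Ub|^2$ and $|q|\le(\bar c+Cm)\eta$. Moreover, $\partial_t\zeta=\lambda|\partial_\xi\zeta|$. So \eqref{eq:E} becomes
\[
E(t)\le CK\int_t^{t_*}E\,\dd t'+\int_t^{t_*}\big(Cm+\bar c-\lambda\big)\int|\partial_\xi\zeta|\,\eta\,\dd\xi\,\dd t'.
\]
By Step~2, the last term is nonpositive for $t$ close to $t_*$. Gr\"onwall's inequality then gives $E=0$ on an interval to the left of $t_*$, which contradicts the choice of $t_*$.

Hence $E=0$ on $[0,T]$. Letting $R\to1$ and $\lambda\to\bar c$, we obtain $U=\Ub$ in $\Delta$. \qed

\appendix
\section{A Lemma on the Final Expansion}
The flow used here is the classical reflection of a centered rarefaction wave from a wall; see \cite{CF}. We include the construction because we need a bound on its duration.

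\begin{lemma}\label{lem:expand}
Let $W>\bar h:=h(\bar v)$. There is an entropy solution, defined for all $t>0$ and Lipschitz on $\{t\ge t_1\}$ for every $t_1>0$, that starts from the state of rest with $h=W$ and equals $\Ub$ for
\[
t\ge\frac1{\hat c(W)}+\frac{d\,\bar v}W+\frac1{\bar c}.
\]
\end{lemma}

\begin{proof}
Start with the $2$-rarefaction wave centered at $(x,t)=(0,0)$, in which $z=-W$ and $\bar h\le w\le W$. It has the constant state $(\bar h,-W)$ behind it, and its head reaches the wall at time $t_0=1/\hat c(W)$.

In the zone of reflection we take $(w,z)\in[\bar h,W]\times[-W,-\bar h]$ as independent variables. The equations become $x_z=c\,t_z$ and $x_w=-c\,t_w$. They are compatible if
\[
t_{wz}=\kappa\,(t_w-t_z),\qquad\kappa=\frac d{4h}.
\]
The side $z=-W$ corresponds to the $1$-characteristic that leaves the wall at time $t_0$ and crosses the fan $x=ct$. On it, $t=t_0(\hat c(W)/c)^{1/2}$. We prescribe the same formula on the side $w=W$. This linear Goursat problem has a unique smooth solution, which is symmetric under $(w,z)\mapsto(-z,-w)$. We recover $x$ from $x(W,-W)=1$. By symmetry, $x=1$ on the diagonal $w=-z$.

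The functions $a=-t_w$ and $b=t_z$ satisfy
\[
a_z=\kappa\,(a+b),\qquad-b_w=\kappa\,(a+b).
\]
Integrated from the sides $z=-W$ and $w=W$, this is a Volterra system with a positive kernel, so it obeys a comparison principle. The pair $a=b=1/c$ is a solution. On $z=-W$ we have $W/2\le h\le W$, and hence
\[
0<ca=\frac d{4h}\Big(\frac c{\hat c(W)}\Big)^{1/2}\le\frac d{2W}.
\]
The same holds for $cb$ on $w=W$. Thus $0<a,b\le d/(2Wc)$ on the whole square. Integrating along the diagonal and using $\dd v=-\dd h/c$, we obtain
\[
t(\bar h,-\bar h)=t_0+\int_{\bar h}^W(a+b)\,\dd h\le t_0+\frac{d\,\bar v}W.
\]

Since $x_w,x_z,t_z>0$ and $t_w<0$, the map $(w,z)\mapsto(x,t)$ has a positive Jacobian. It is also injective, because $x$ or $t$ is strictly monotone along every segment. It maps the triangle $\bar h\le w\le-z\le W$ into $0<x\le1$, and its inverse is a smooth solution with $u=0$ on the wall.

The side $w=\bar h$ is mapped to a $2$-characteristic that joins the tail of the fan to the wall. From each of its points, draw the straight $1$-characteristic that carries the state $(\bar h,z)$. The later lines start farther to the right and are slower, so they diverge and form a simple wave. The last one leaves the wall at time $t(\bar h,-\bar h)$ with speed $-\bar c$, and above it we set $U=\Ub$. The resulting flow is continuous and piecewise smooth for $t>0$, and it has all the stated properties.
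\end{proof}

\end{document}
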